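\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\id}{\mathbf{I}}
\newcommand{\dz}[1]{\langle #1\rangle}

\begin{document}
\title{Almost reducibility of subcritical cocycles\\ over arbitrary minimal translations of a torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the smooth form of the almost reducibility conjecture for any number of frequencies, with no arithmetic hypothesis. Over every minimal translation of a torus, a subcritical analytic $\SL(2,\C)$ cocycle has conjugates converging to a constant in the $C^\infty$ topology if and only if it is null-homotopic. For a set of frequency vectors that is residual and of full measure, the convergence holds on every smaller complex strip. We also determine a large class of frequencies for which real cocycles admit real conjugacies.
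\end{abstract}

\section{Introduction}
Avila's global theory \cite{Av-global} sorts analytic cocycles over a rotation of the circle by the behaviour of the Lyapunov exponent at complex phases. Its main structural statement is the almost reducibility conjecture of Avila and Jitomirskaya \cite{AJ}: a cocycle that grows subexponentially on a complex strip can be conjugated arbitrarily close to a constant. The same question can be asked over a torus of any dimension, and it is the subject of this paper.

The objects are pairs $(\alpha,A)$, where $x\mapsto x+\alpha$ is a minimal translation of $\T^d=\R^d/\Z^d$ and $A$ is a holomorphic map from the strip
\[\Omega_h=\{x+iy\in\C^d/\Z^d : |y|<h\}\]
to $\SL(2,\C)$. The pair is \emph{subcritical} if its Lyapunov exponent vanishes on each torus $\T^d+iy$ in the strip.

For $d=1$, Avila proved the conjecture for all irrational $\alpha$, first in the exponentially Liouville case \cite{Av-I} and then in general \cite{Av-KAM}. The recent preprint \cite{metrics} treats matrices of any size, again with one frequency. Hou and You \cite{HY} obtained an all-frequency theorem near constants for the corresponding flows. For $d\geq2$, the theorems of Eliasson \cite{El} and Chavaudret \cite{Ch} require that $\alpha$ be Diophantine and that $A$ be close to a constant. At the other end of the scale of regularity, Bochi and Navas \cite{BN} conjugate cocycles of subexponential growth $C^0$-close to isometric ones. Fayad and Krikorian \cite[Sec.~5.1]{FK} raise the problem of global almost reducibility with several frequencies, in both the smooth and the analytic categories; they phrase it with stability in place of subcriticality.

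The arithmetic of $\alpha$ is the chief obstacle to a general result. Write $\dz{\theta}$ for the distance from $\theta$ to $\Z$, and set
\begin{equation}
\psi(K)=\min\{\dz{j\cdot\alpha} : j\in\Z^d,\ 0<|j|<K\}.
\end{equation}
For $d=1$ one has $\psi(K)\geq1/(2K)$ along the denominators of $\alpha$, so every frequency has scales that are free of small divisors. For $d\geq2$ there may be no such scale. Vectors of the kind introduced by Yoccoz \cite{Yo} satisfy $\psi(K)\leq e^{-K}$ for \emph{all} large $K$. The first part of our theorem includes these vectors.

\begin{theorem}\label{thm:main}
Let $\alpha$ define a minimal translation of $\T^d$, and let $(\alpha,A)$ be subcritical on $\Omega_h$.
\begin{enumerate}
\item The cocycle is smoothly almost reducible if and only if $A\colon\T^d\to\SL(2,\C)$ is null-homotopic. This condition always holds if $d\leq2$, or if $A$ is real.
\item If $\alpha$ is intermittently Diophantine, the cocycle is almost reducible on $\Omega_{h'}$ for every $h'<h$. Such vectors $\alpha$ form a residual set of full measure.
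\item If $A$ is real, the conjugacies in part 2 can be taken real. So can those in part 1, provided that $\psi(K)\geq\exp(-K^\nu)$ for some $\nu$ and all large $K$.
\end{enumerate}
\end{theorem}

Section 2 explains the terms used. Two stronger statements are not proved here: convergence on a fixed strip for the vectors left out of part 2, and reality of the conjugacies for the vectors left out of part 3.

Section 3 gives a growth estimate that holds for every $\alpha$. Section 4 deduces the theorem from it, by one construction for scales without small divisors and by another that exploits a very small divisor. Section 5 gives examples and compares the two notions of almost reducibility.

\section{Definitions}
\subsection{Cocycles and conjugacies}
We write $e(\theta)=e^{2\pi i\theta}$ and use the operator norm on matrices. Thus $\|P^{-1}\|=\|P\|\geq1$ on $\SL(2,\C)$. Minimality means that $\dz{j\cdot\alpha}>0$ for all $j\neq0$. The iterates of the cocycle are
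\[A_n(z)=A(z+(n-1)\alpha)\cdots A(z),\qquad A_{-n}(z)=A_n(z-n\alpha)^{-1},\]
and we put
\[u_n(z)=\log\|A_n(z)\|,\qquad \ell_n(y)=\int_{\T^d}u_n(x+iy)\,dx,\qquad L(y)=\lim_{n\to\infty}\frac{\ell_n(y)}{n}.\]
Each $u_n$ is continuous, non-negative and plurisubharmonic. Subcriticality means that $L(y)=0$ for $|y|<h$.

A \emph{conjugacy} is an $\SL(2,\C)$-valued map $B$ that is $\Z^d$-periodic up to sign. It replaces $A$ by the periodic map $B(z+\alpha)A(z)B(z)^{-1}$. A cocycle or a conjugacy is \emph{real} if it takes values in $\SL(2,\R)$ at real points.

\begin{definition}
The cocycle is \emph{smoothly almost reducible} if a sequence of smooth conjugates of $A$ converges to a constant in $C^\infty(\T^d,\SL(2,\C))$. It is \emph{almost reducible on $\Omega_{h'}$} if a sequence of conjugates, by conjugacies holomorphic for $|\mathrm{Im}\,z|<h'$, converges to a constant uniformly on $\Omega_{h'}$.
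\end{definition}

By the Cauchy estimates, the second property implies the first.

\subsection{Frequencies}\label{sec:freq}
A minimal $\alpha$ is \emph{Diophantine} if $\psi(K)\geq\gamma K^{-\tau_0}$ for some $\gamma,\tau_0>0$ and all $K$. Otherwise it is \emph{Liouville}.

\begin{definition}
The vector $\alpha$ is \emph{intermittently Diophantine} if there is an integer $\tau\geq10$ such that, for arbitrarily large $K$,
\begin{equation}\label{eq:window}
\psi(K)>K^{-\tau}\quad\text{and}\quad\psi(K^{1/\tau})>K^{-1/4}.
\end{equation}
\end{definition}

Diophantine vectors have this property, with any admissible $\tau>4\tau_0$. Take $\tau=10(d+1)$. For each $n$, the set of $\alpha$ satisfying (\ref{eq:window}) for some $K>n$ is open and has full measure. Intermittently Diophantine vectors are therefore residual. Nothing is required between the scales (\ref{eq:window}), so they include exponentially Liouville vectors.

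\subsection{Linear systems and the return map}\label{sec:systems}
Let $\omega=(\alpha,1)$. A \emph{system} is a smooth map $F\colon\T^{d+1}\to\mathfrak{sl}(2,\C)$. Its transport $\Phi_t(\xi)$ is defined by
\[\partial_t\Phi_t(\xi)=F(\xi+t\omega)\Phi_t(\xi),\qquad\Phi_0=\id.\]
The \emph{monodromy} of the system is the cocycle $x\mapsto\Phi_1(x,0)$. A gauge transformation $G\colon\T^{d+1}\to\SL(2,\C)$ acts by
\[F\mapsto(\partial_\omega G)G^{-1}+GFG^{-1},\qquad\Phi_t(\xi)\mapsto G(\xi+t\omega)\Phi_t(\xi)G(\xi)^{-1}.\]
It conjugates the monodromy by $G(\cdot,0)$.

Every null-homotopic $A$ is a monodromy. Indeed, choose a smooth homotopy $A^s$ that equals $\id$ near $s=0$ and $A$ near $s=1$, and set
\[F(x+s\alpha,s)=\partial_sA^s(x)\,A^s(x)^{-1},\qquad0\leq s\leq1.\]

Suppose that $(k,l)\in\Z^d\times\Z$ satisfies $k\cdot\alpha-l=1/N>0$. The function $w(x,s)=k\cdot x-ls\in\R/\Z$ increases with speed $1/N$ along $\omega$. Hence $\Sigma=\{w=0\}$ is a cross-section with return time $N$. We call $\Phi_N|_\Sigma$ the \emph{return map}.

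\begin{lemma}\label{lem:return}
Two systems with the same return map are gauge equivalent. If both are real, so is the gauge transformation.
\end{lemma}
\begin{proof}
The map $(\sigma,t)\mapsto\sigma+t\omega$ identifies $\T^{d+1}$ with the quotient of $\Sigma\times\R$ by $(\sigma,t+N)\sim(\sigma+N\omega,t)$. If the transports $\Phi$ and $\Phi'$ have the same return map, then $\Phi'_t(\sigma)\Phi_t(\sigma)^{-1}$ descends to this quotient. It is the required gauge transformation.
\end{proof}

\section{Growth of subcritical cocycles}
Subcriticality is an asymptotic condition and carries no rate. In this section we obtain a rate that depends on $\alpha$ only through the single number $\psi(K)$.

\begin{proposition}\label{prop:growth}
Let $(\alpha,A)$ be subcritical on $\Omega_h$, let $h'<h$, and let $p\geq1$ be an integer. For all sufficiently large $K$,
\begin{equation}\label{eq:growth}
u_n(z)\leq\frac{K^2}{\psi(K)}+\frac{|n|}{K^p}\qquad\text{for all }n\in\Z,\ z\in\Omega_{h'}.
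\end{equation}
\end{proposition}

The closest earlier estimates are those in Bourgain's proof of continuity of the Lyapunov exponent for arbitrary frequency vectors \cite{Bo-cont}, extended by Powell \cite{Po}. We need the exponent $p$ to be arbitrary while the first term stays fixed.

\subsection{An inequality from hyperbolic geometry}
The first lemma is an integrated form of the avalanche principle of Goldstein and Schlag \cite{GS}. Fix $y$, regard the $u_m$ as functions on $\T^d+iy$, and define
\[o_m=\|u_m(\cdot+m\alpha)-u_m\|_{L^1}+\|u_{2m}(\cdot+m\alpha)-u_{2m}\|_{L^1}.\]

\begin{lemma}\label{lem:four}
There is an absolute constant $\kappa$ such that, if $L(y)=0$, then for every $n\geq1$
\[\ell_{2n}(y)-\ell_n(y)\leq n\sum_{m=n,2n,4n,\ldots}\frac{6o_m+\kappa}{m}.\]
\end{lemma}
\begin{proof}
The quantity $\log\|PQ^{-1}\|$ is half the distance between the images of a base point under $P^{-1}$ and $Q^{-1}$ in hyperbolic three-space. It therefore satisfies Gromov's four-point condition \cite{Gr}, with some constant $\kappa$: of the three sums of distances obtained by pairing off four points, the two largest differ by at most $\kappa$.

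Fix $z$ and $m$, and let $\delta_{ij}$ be these distances between the matrices $A_{im}(z)$, $0\leq i\leq4$. Thus $\delta_{ij}=u_{(j-i)m}(z+im\alpha)$ for $i<j$. Put $a=\delta_{01}$ and $b=\delta_{02}$. Let $\theta$ be the largest of the numbers $|\delta_{i,i+1}-a|$ and $|\delta_{i,i+2}-b|$.

Suppose that $b-a>2\theta+\kappa$. Then $\delta_{02}+\delta_{13}>\delta_{01}+\delta_{23}+\kappa$, and so
\[\delta_{03}\geq\delta_{02}+\delta_{13}-\delta_{12}-\kappa\geq2b-a-2\theta-\kappa.\]
It follows that $\delta_{03}+\delta_{24}>\delta_{02}+\delta_{34}+\kappa$, and so
\[\delta_{04}\geq\delta_{03}+\delta_{24}-\delta_{23}-\kappa\geq3b-2a-4\theta-2\kappa.\]
This gives
\[(u_{4m}-u_{2m})_+\geq2(u_{2m}-u_m)_+-4\theta-2\kappa.\]
The same inequality is trivial if $b-a\leq2\theta+\kappa$, so it holds for every $z$.

Now $\int\theta\leq3o_m$. Hence the numbers $\mu_m=\frac1m\int(u_{2m}-u_m)_+$ satisfy $\mu_m-\mu_{2m}\leq(6o_m+\kappa)/m$. They tend to zero, since $\mu_m\leq\ell_{2m}/m$. Sum over $m$ and use $\ell_{2n}-\ell_n\leq n\mu_n$.
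\end{proof}

\subsection{Counting resonant scales}
Say that $m\geq1$ is \emph{$J$-resonant} if some $j\in\Z^d$ with $0<|j|\leq J$ satisfies
\[\frac1{Jm}<\dz{j\cdot\alpha}<\frac Jm.\]

\begin{lemma}\label{lem:count}
For $J\geq2$, at most $C(d)\log J$ powers of two are $J$-resonant.
\end{lemma}
\begin{proof}
We may take $\alpha\in[0,1]^d$. Let $\lambda(j,l)=j\cdot\alpha-l$. Let $V$ be the finite set of $(j,l)\in\Z^{d+1}$ with $0<|j|\leq J$ and $|\lambda(j,l)|\leq1/2$. Choose $v_1,v_2,\ldots\in V$ in turn, with $|\lambda(v_i)|$ minimal among the elements of $V$ outside the span of $v_1,\ldots,v_{i-1}$. There are at most $d+1$ of them, and $|\lambda(v_i)|$ is non-decreasing.

Given $v\in V$, let $i$ be least such that $v$ lies in the span of $v_1,\ldots,v_i$. By Cramer's rule the coefficients of $v$ are at most $CJ^{d+1}$ in absolute value. Therefore
\[|\lambda(v_i)|\leq|\lambda(v)|\leq CJ^{d+1}|\lambda(v_i)|.\]
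So the logarithms of the $J$-resonant numbers lie in $d+1$ intervals of length $C\log J$.
\end{proof}

We also use a standard bound on Fourier coefficients. Let $v$ be continuous and plurisubharmonic on $\Omega_s$, with $0\leq v\leq M$. On any torus $\T^d+iy$ with $|y|\leq s'<s$,
\begin{equation}\label{eq:tail}
\sum_{|j|>J}|\hat v(j)|^2\leq C(d,s-s')\frac{M^2}{J}.
\end{equation}
Indeed, in one variable the Riesz representation gives $|\hat v(j)|\leq CM/|j|$; see \cite[Chap.~4]{Bo-book}. Apply this in each coordinate with the others frozen, and use Parseval's identity.

\subsection{Proof of Proposition \ref{prop:growth}}
Let $I=3p+1$ and $\epsilon=1/(3I+3)$. Fix $h>s_0>\cdots>s_I=h'$. Let $n_1$ be the least power of two that is at least $K/\psi(K)$. We show by induction on $i\leq I$ that, for large $K$,
\begin{equation}\label{eq:induct}
u_n\leq X_i+\rho_in\ \text{ on }\Omega_{s_i}\text{ for all }n\geq0,\qquad X_i=n_1K^{(i+1)\epsilon},\quad\rho_i=K^{\epsilon-i/3}.
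\end{equation}
The case $i=0$ holds because $A$ is bounded on $\Omega_{s_0}$. The case $i=I$ implies (\ref{eq:growth}). Assume (\ref{eq:induct}) for some $i<I$, and write $X,\rho$ for $X_i,\rho_i$. Note that $\rho n_1\leq X$. Constants $C$ will not depend on $K$.

Fix $y$ with $|y|\leq(s_i+s_{i+1})/2$. Suppose that $m$ is not $J$-resonant, and let $v$ be $u_m$ or $u_{2m}$. Then $0\leq v\leq M:=X+2\rho m$. We estimate $v(\cdot+m\alpha)-v$ in $L^2$ by dividing its Fourier modes into three groups.
\begin{itemize}
\item The modes with $|j|>J$ contribute at most $CMJ^{-1/2}$, by (\ref{eq:tail}).
\item The modes with $\dz{j\cdot\alpha}\leq1/(Jm)$ contribute at most $2\pi M/J$.
\item The remaining modes have $\dz{j\cdot\alpha}\geq J/m$. Let $\bar v$ be the average of $v(\cdot+l\alpha)$ over $0\leq l<\lceil m/J\rceil$. Averaging multiplies each of these modes by a number of modulus at most $1/2$. The cocycle identity gives $|v(\cdot+l\alpha)-v|\leq2\sup u_l$, so $|v-\bar v|\leq2(X+\rho m/J)$. These modes therefore contribute at most $8(X+\rho m/J)$.
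\end{itemize}
Let $J(m)\geq2$ be the least power of two for which $m$ is $J(m)$-resonant. It exists because $\alpha$ is minimal. Taking $J=J(m)/2$ above, we obtain
\[o_m\leq C\bigl(X+\rho mJ(m)^{-1/2}\bigr).\]
This bound is trivial if $J(m)=2$.

If $m\geq n_1$ and $0<|j|\leq J<K$, then $\dz{j\cdot\alpha}\geq\psi(K)>J/m$. Hence $J(m)\geq K$ for $m\geq n_1$. By Lemma \ref{lem:count}, with both sums taken over powers of two,
\[\sum_{m\geq n_1}J(m)^{-1/2}\leq C\sum_{J\geq K}J^{-1/2}\log J\leq CK^{-1/2}\log K.\]
Put $\rho'=\rho K^{-1/2}\log K$. For $n=2^qn_1$, Lemma \ref{lem:four} gives $\ell_{2n}-\ell_n\leq C(X+\rho'n)$. Since $\ell_{n_1}\leq2X$, we get
\[\ell_n(y)\leq C\bigl((q+1)X+\rho'n\bigr).\]
As $u_n\geq0$, the sub-mean value inequality gives the same bound for $u_n$ on $\Omega_{s_{i+1}}$, with a larger $C$.

Write an arbitrary $n$ as a sum of distinct numbers $2^qn_1$ and a remainder smaller than $n_1$. Subadditivity yields
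\[u_n\leq CX\log^2(2+n/n_1)+C\rho'n\quad\text{on }\Omega_{s_{i+1}}.\]
Finally, $\log^2(2+x)\leq C\log^2K+xK^{-p-3}$ for all $x\geq0$ when $K$ is large. Thus
\[u_n\leq CX\log^2K+C(\rho'+K^{-p-2})n\leq X_{i+1}+\rho_{i+1}n,\]
which completes the induction.\qed

\section{From subcritical cocycles to constants}
Theorem \ref{thm:main} rests on the next two propositions. In both, $(\alpha,A)$ is subcritical on $\Omega_h$.

\begin{proposition}\label{prop:dio}
If $\alpha$ is intermittently Diophantine, the cocycle is almost reducible on $\Omega_{h'}$ for every $h'<h$. If $A$ is real, the conjugacies can be taken real.
\end{proposition}

\begin{proposition}\label{prop:liou}
If $\alpha$ is Liouville and $A$ is null-homotopic, then a sequence of smooth conjugates of $A$ converges to $\id$ in $C^\infty$. If $A$ is real, and $\psi(K)\geq\exp(-K^\nu)$ for some $\nu$ and all large $K$, the conjugacies can be taken real.
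\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Every minimal $\alpha$ is Diophantine or Liouville. Together with Section \ref{sec:freq}, the propositions therefore give parts 2 and 3, and sufficiency in part 1.

For necessity, write $A=B(\cdot+\alpha)^{-1}\tilde AB$ with $\tilde A$ close to a constant. Then $A$ is homotopic to $B(\cdot+\alpha)^{-1}B$. The periodic maps $B(\cdot+s\alpha)^{-1}B$, $0\leq s\leq1$, join this to $\id$.

Lastly, $\SL(2,\C)$ retracts onto $S^3$ and $\SL(2,\R)$ onto a circle. So $A$ is null-homotopic in $\SL(2,\C)$ if $d\leq2$ or if $A$ is real.
\end{proof}

\subsection{Intermittently Diophantine frequencies}
As in \cite{AJ,Av-I}, the conjugacy will be made from approximate Bloch waves. We obtain them by a Gaussian average along orbits, and we only need to control their Wronskians.

\begin{proof}[Proof of Proposition \ref{prop:dio}]
Choose $\sigma>0$ with $h''=h'+\sigma<h$, and take a large $K$ satisfying (\ref{eq:window}). Apply Proposition \ref{prop:growth} at the scale $K^{1/\tau}$, with $p=\tau(\tau+3)$. It gives
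\begin{equation}\label{eq:sqrt}
u_n\leq K^{2/\tau+1/4}+1\leq\sqrt K\quad\text{on }\Omega_{h''},\qquad|n|\leq K^{\tau+3}.
\end{equation}

Let $N=K^{\tau+1}$. Put $g(n)=\exp(-n^2/N^2)$ for $|n|\leq NK$, and $g(n)=0$ otherwise. The sums
\[\Gamma_l(\zeta)=\sum_mg(m+l)g(m)e(m\zeta)\]
satisfy
\begin{equation}\label{eq:gamma}
|\Gamma_l(\zeta)|\leq CN\ \text{ for all }\zeta\in\R,\qquad|\Gamma_l(\zeta)|\leq CNe^{-K^2}\ \text{ if }\dz\zeta\geq\tfrac12K^{-\tau}.
\end{equation}
Indeed, removing the truncation changes the sum by $O(Ne^{-K^2})$. Poisson summation bounds the untruncated sum by $CN\exp(-\pi^2N^2\dz\zeta^2/2)$.

For $\C^2$-valued functions, let $(Us)(z)=A(z)^{-1}s(z+\alpha)$. Then $\det(Us,Us')(z)=\det(s,s')(z+\alpha)$. Let $e_+,e_-$ be the standard basis of $\C^2$. For $\theta\in\R/\Z$, define
\[s_\pm=\sum_ng(n)e(\mp n\theta)U^ne_\pm,\qquad W=\det(s_+,s_-).\]
We have $\int_0^1W\,d\theta=\sum_ng(n)^2\geq1$. Fix $\theta$ so that $\mathrm{Re}\,\hat W(0)\geq1$.

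Let $a,b\in\{+1,-1\}$ and $\iota\in\{0,1\}$. Put $\Delta=\det(U^\iota s_a,s_b)$ and $c_l=\det(U^{l+\iota}e_a,e_b)$. Expanding the determinant gives
\[\hat\Delta(j)=\sum_{|l|\leq2NK}e(-al\theta)\,\hat c_l(j)\,\Gamma_l\bigl(j\cdot\alpha-(a+b)\theta\bigr).\]
By (\ref{eq:sqrt}), $|\hat c_l(j)|\leq\exp(\sqrt K-2\pi h''|j|)$. Hence on $\Omega_{h'}$
\begin{equation}\label{eq:mode}
|\hat\Delta(j)e(j\cdot z)|\leq\exp(2\sqrt K-2\pi\sigma|j|).
\end{equation}
By (\ref{eq:gamma}), this bound gains a factor $e^{-K^2}$ unless $\dz{j\cdot\alpha-(a+b)\theta}<\frac12K^{-\tau}$. By (\ref{eq:window}), at most one $j$ with $|j|<K/2$ is exceptional in this sense. It is $0$ if $a+b=0$. If $a+b=\pm2$, it is $\pm j_0$ for a certain $j_0$, or there is none. So on $\Omega_{h'}$ each $\Delta$ equals a single Fourier mode, possibly zero, up to $O(e^{-3\sigma K})$.

In particular, $W=\hat W(0)+O(e^{-3\sigma K})$ has positive real part. Thus $Y=W^{-1/2}(s_+,s_-)$ is a holomorphic map $\Omega_{h'}\to\SL(2,\C)$. The conjugate $\tilde A(z)=Y(z+\alpha)^{-1}A(z)Y(z)$ has inverse
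\[\frac1{\sqrt{W(z)}\sqrt{W(z+\alpha)}}
\begin{pmatrix}\det(Us_+,s_-)&\det(Us_-,s_-)\\-\det(Us_+,s_+)&-\det(Us_-,s_+)\end{pmatrix}.\]
Up to $O(e^{-2\sigma K})$, the diagonal of $\tilde A$ is therefore constant. To the same accuracy, its upper and lower off-diagonal entries are constant multiples of $e(-j_0\cdot z)$ and $e(j_0\cdot z)$, bounded as in (\ref{eq:mode}).

If $j_0$ does not exist, or if $|j_0|>K^{2/3}$, the off-diagonal entries are $O(e^{-2\sigma K^{2/3}})$. Otherwise we conjugate further by
\[Z(z)=\diag\bigl(e(j_0\cdot z/2),e(-j_0\cdot z/2)\bigr).\]
This makes the main terms constant and multiplies the error by at most $e^{2\pi hK^{2/3}}$. In either case we have a conjugate, again called $\tilde A$, such that $M=\tilde A(0)$ satisfies
\[\sup_{\Omega_{h'}}\|\tilde A-M\|\leq e^{-\sigma K^{2/3}},\qquad\|M\|\leq e^{3\sqrt K}.\]

It remains to bound $M$ independently of $K$. A constant unitary conjugacy makes both diagonal entries of $M$ equal to $T=\frac12\mathrm{tr}\,M$. The product of the other two entries is then $T^2-1$. A diagonal conjugacy of norm at most $\|M\|^{1/2}$ makes both of them at most $1+|T|$ in modulus. The error still tends to zero as $K\to\infty$.

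If $|T|\geq2$, the new $M$ has an eigenvalue of modulus at least $3$, and its spectral projections are bounded by an absolute constant. For large $K$ the cocycle $\tilde A$ would then preserve and expand a cone, contradicting $L(0)=0$. So $|T|<2$. The matrices $M$ are bounded, and a subsequence converges.

Now let $A$ be real. By the Cayley transform, which is unitary, we may suppose that $A$ takes values in $\SU(1,1)$ on $\T^d$. There $U$ commutes with $(v_1,v_2)\mapsto(\bar v_2,\bar v_1)$, so this involution exchanges $s_+$ and $s_-$. Thus $W$ is real on $\T^d$, and hence positive. It follows that $Y$ takes values in $\SU(1,1)$ at real points, as does $Z$. After returning to $\SL(2,\R)$, we can normalise $M$ with a rotation and a real diagonal matrix.
\end{proof}

\subsection{Liouville frequencies}\label{sec:liou}
We turn to the first assertion of Proposition \ref{prop:liou}. It is enough to fix $r\geq1$ and find conjugates converging to $\id$ in $C^r$. There are three steps.
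\begin{itemize}
\item We realise $A$ as a monodromy, and find a cross-section whose return map is small on the exponential scale of the return time.
\item We factor the return map into a bounded number of elementary matrices.
\item We build a system that performs these factors one after another, and shrink each of them by a slowly varying diagonal gauge transformation.
\end{itemize}
Spreading a given map over a long orbit, so as to obtain it from a map close to the identity, is a familiar idea for diffeomorphisms; see \cite{BGH}. Here the return map changes with the cross-section, so its cost must be compared with the return time.

The second step is a quantitative version of Vaserstein's factorisation \cite{Va}. It uses the following theorem, which refines one of Calder and Siegel \cite{CS}. Their theorem was applied to cocycles by Bochi \cite{Bochi}.

\begin{theorem}[Manin {\cite[Thm.~5.5(i)]{Ma}}]\label{thm:manin}
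Let $\mathcal X$ and $\mathcal Y$ be finite complexes, with $\mathcal Y$ simply connected. There is a constant $C$ such that any two homotopic $\lambda$-Lipschitz maps $\mathcal X\to\mathcal Y$ are joined by a $C(\lambda+1)^C$-Lipschitz homotopy that is $C$-Lipschitz in the time variable.
\end{theorem}

Write $E_+(f)=\left(\begin{smallmatrix}1&f\\0&1\end{smallmatrix}\right)$ and $E_-(f)=\left(\begin{smallmatrix}1&0\\f&1\end{smallmatrix}\right)$. A matrix in $\SL(2,\C)$ with upper left entry $a\neq0$ factors as
\begin{equation}\label{eq:LU}
\begin{pmatrix}a&b\\c&*\end{pmatrix}=E_-(c/a)\,E_+(a)\,E_-(-1/a)\,E_+(a-1)\,E_-(1)\,E_+(b/a-1).
\end{equation}

\begin{lemma}\label{lem:factor}
There are constants $m=m(d)$ and $C=C(d,r)$ with the following property. Let $P\colon\T^{d+1}\to\SL(2,\C)$ be smooth and null-homotopic, with $\|P\|_{C^r}\leq X$ and $X\geq2$. Then
\begin{equation}\label{eq:word}
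P=E_+(f_{2m})E_-(f_{2m-1})\cdots E_+(f_2)E_-(f_1)
\end{equation}
for smooth functions $f_i$ with $\|f_i\|_{C^r}\leq X^C$.
\end{lemma}
\begin{proof}
By the Gram--Schmidt process, $P=QS$ with $Q$ in $\SU(2)$ and $S$ upper triangular with positive diagonal. The first column of $P$ has length at least $1/X$. So $Q$ and $S$ have $C^r$ norm at most $X^C$, and the upper left entry of $S$ is at least $1/X$. The map $Q$ is null-homotopic.

Apply Theorem \ref{thm:manin} to $\id$ and $Q$, and cut the homotopy into $n=n(d)$ equal time intervals. This gives $Q=Q_1\cdots Q_n$, where each $Q_i$ is $X^C$-Lipschitz and within $1/8$ of $\id$. Mollify $Q_1,\ldots,Q_{n-1}$ at a scale $X^{-C}$ and project back to $\SU(2)$, so that each moves by at most $1/(8n)$. Then redefine $Q_n$ so that the product is still $Q$. All the factors are now smooth, within $1/4$ of $\id$, and of $C^r$ norm at most $X^C$.

Apply (\ref{eq:LU}) to each $Q_i$ and to $S$, and insert trivial factors to make the signs alternate.
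\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:liou}, complex case]
Fix a system $F$ with monodromy $A$, and put $p=r+3$. For small $\gamma>0$, let $k$ be a shortest non-zero integer vector with
\[\dz{k\cdot\alpha}<\gamma|k|^{-2p}.\]
It exists because $\alpha$ is Liouville, and $|k|\to\infty$ as $\gamma\to0$. From now on constants may depend on $\alpha,A,F,r$, but not on $\gamma$.

Changing the sign of $k$ if necessary, write $k\cdot\alpha-l=\dz{k\cdot\alpha}=1/N$. Define $w$ and $\Sigma$ as in Section \ref{sec:systems}, and set $\Lambda=N|k|^{1-p}$. Since $N>|k|^{2p}/\gamma$,
\begin{equation}\label{eq:Lambda}
\log N\leq\sqrt N\leq\Lambda.
\end{equation}

Let $K=|k|^{1/2}$. As $k$ is shortest, $\psi(K)\geq\gamma|k|^{-p}>|k|^p/N$. Proposition \ref{prop:growth}, with exponent $2p$, gives $u_n\leq2\Lambda$ on $\T^d$ for $0\leq n\leq N$. Hence $\|\Phi_t\|\leq Ce^{2\Lambda}$ for $0\leq t\leq N$. By variation of constants, each further derivative in $\xi$ multiplies this bound by at most $CNe^{2\Lambda}$. With (\ref{eq:Lambda}), we find
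\begin{equation}\label{eq:Cr}
\|\Phi_N\|_{C^r}\leq e^{C\Lambda}.
\end{equation}

The map $\Phi_N$ is null-homotopic through the maps $\Phi_t$. By Lemma \ref{lem:factor}, it has a factorisation (\ref{eq:word}) with
\begin{equation}\label{eq:need}
m\text{ independent of }\gamma,\qquad\|f_i\|_{C^r}\leq e^{C\Lambda}.
\end{equation}

For $1\leq i\leq2m$, fix a smooth function $\chi_i$ of integral $1$, supported in the part of the interval $(\frac{i-1}{2m},\frac i{2m})$ where $|\sin2\pi mw|\geq1/2$. Let $\mathbf n_i=E_-(1)-\id$ for odd $i$, and $\mathbf n_i=E_+(1)-\id$ for even $i$. Representing $w=w(\xi)$ in $[0,1)$, set
\[F'(\xi)=\frac1N\sum_{i=1}^{2m}\chi_i(w)\,f_i(\xi-Nw\omega)\,\mathbf n_i.\]
This system vanishes near $\Sigma$, so it is smooth. Along an orbit segment between two visits to $\Sigma$, the point $\xi-Nw\omega$ is the starting point of the segment. The return map of $F'$ is therefore the product (\ref{eq:word}). By Lemma \ref{lem:return}, $F'$ is gauge equivalent to $F$.

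Let $D=|k|\Lambda=N|k|^{-r-1}$ and $\beta=D\sin2\pi mw$. On the support of $\chi_i$, we have $\beta\geq D/2$ for odd $i$ and $\beta\leq-D/2$ for even $i$. The gauge transformation $\diag(e^\beta,e^{-\beta})$ thus takes $F'$ to
\[F''=\frac{2\pi mD}{N}\cos(2\pi mw)\begin{pmatrix}1&0\\0&-1\end{pmatrix}
+\frac1N\sum_{i=1}^{2m}e^{-2|\beta|}\chi_i(w)\,f_i(\xi-Nw\omega)\,\mathbf n_i.\]
The gradient of $w$ is $O(|k|)$, and both $D$ and $|k|$ are at most $N$. By (\ref{eq:Lambda}) and (\ref{eq:need}),
\[\|F''\|_{C^r}\leq C\frac DN|k|^r+Ce^{-D}(DN|k|)^re^{C\Lambda}\leq\frac C{|k|}+e^{(C-|k|)\Lambda}.\]
This tends to zero with $\gamma$. The monodromy of $F''$ is a smooth conjugate of $A$, and it converges to $\id$ in $C^r$.
\end{proof}

\subsection{Real conjugacies}
The argument following (\ref{eq:need}) is real whenever the system and the $f_i$ are. However, a product of a bounded number of real elementary matrices can only turn by a bounded angle. We must therefore first make the angle of the return map nearly independent of the base point.

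\begin{proof}[Proof of Proposition \ref{prop:liou}, real case]
For $P\in\SL(2,\C)$, let $a(P)$ be the upper left entry of its Cayley transform. We normalise so that $a(R_\theta)=e^{i\theta}$ for the rotation $R_\theta$. The function $a$ is linear in $P$, and $|a(P)|\leq\|P\|$. For real $P$ and $Q$, the form of the matrices in $\SU(1,1)$ gives
\begin{equation}\label{eq:a}
|a(P)|\geq1,\qquad a(R_\theta P)=a(PR_\theta)=e^{i\theta}a(P),\qquad\mathrm{Re}\,\frac{a(PQ)}{a(P)a(Q)}>0.
\end{equation}
Moreover $P=R_{\arg a(P)}S$, with $S$ symmetric and positive.

Let $\bar u_n$ be the supremum of $u_n$ on $\Omega_{h/2}$. We claim that the argument of $a(A_n)$ changes by at most $C(1+\bar u_n)$ along any real segment of length at most $\sqrt d$. Take a real point $x$ and a real unit vector $v$. Multiply $f(\zeta)=a(A_n(x+\zeta v))$ by a unimodular constant so that $f(0)\geq1$. By Jensen's formula, $f(\zeta)+\overline{f(\bar\zeta)}$ has at most $C\bar u_n$ zeros in $|\zeta|\leq h/4$. On a real interval without such zeros, $\arg f$ changes by at most $\pi$. The claim follows.

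By (\ref{eq:a}), the winding numbers of $a(A_n)$ are $n$ times those of $a(A)$. Proposition \ref{prop:growth} gives $\bar u_n=o(n)$, so these winding numbers vanish. Hence $A$ is null-homotopic in $\SL(2,\R)$, and we can choose $F$ real.

Let $\phi_t(\xi)$ be the continuous argument of $a(\Phi_t(\xi))$ with $\phi_0=0$. By (\ref{eq:a}) and continuity,
\begin{equation}\label{eq:quasi}
|\phi_{t+t'}(\xi)-\phi_t(\xi+t'\omega)-\phi_{t'}(\xi)|<\pi/2.
\end{equation}
Together with the claim, this shows that the oscillation of $\phi_t$ on $\T^{d+1}$ is at most $C(1+\bar u_{\lfloor t\rfloor})$.

Choose $k,N,\Lambda$ as in Section \ref{sec:liou}. We may assume that $\nu$ is a positive integer. Put $q=\lceil Ne^{\sqrt N}\rceil$. Apply Proposition \ref{prop:growth} with $K=N^{1/(2\nu)}$ and exponent $2\nu$. Since $\psi(K)\geq e^{-\sqrt N}$, it gives $\bar u_n\leq q+n/N$. So the oscillation of $\phi_{qN}$ is at most $Cq$. By (\ref{eq:quasi}), the function
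\[\bar\phi(\xi)=\frac1q\sum_{i=0}^{q-1}\phi_N(\xi+iN\omega)\]
is within $\pi/2$ of $\phi_{qN}/q$. Its oscillation is therefore bounded independently of $\gamma$. Furthermore,
\[\bar\phi-\phi_N=\eta(\cdot+N\omega)-\eta,\qquad\text{where}\quad\eta(\xi)=\frac1q\sum_{0\leq i'<i<q}\phi_N(\xi+i'N\omega).\]
We have $|\phi_N|\leq CN$ by (\ref{eq:quasi}), and $q\leq e^{C\Lambda}$ by (\ref{eq:Lambda}). With (\ref{eq:Cr}) and $|a|\geq1$, it follows that $\bar\phi$ and $\eta$ have $C^r$ norm at most $e^{C\Lambda}$.

Apply the gauge transformation $R_\eta$. By (\ref{eq:a}), the transport at time $N$ becomes $R_{\bar\phi}S$, where $S$ is symmetric and positive with $\|S\|_{C^r}\leq e^{C\Lambda}$. After subtracting a constant in $2\pi\Z$, the function $\bar\phi$ is bounded independently of $\gamma$. So $R_{\bar\phi}$ is a bounded power of a rotation whose angle is everywhere at most $\pi/3$. The upper left entry of $S$ is at least $\|S\|^{-1}$. Applying (\ref{eq:LU}) to these factors gives a real factorisation satisfying (\ref{eq:need}). The rest of the proof in Section \ref{sec:liou} now applies without change.
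\end{proof}

\section{Examples and converses}
\subsection{Schr\"odinger cocycles}
Let $V$ be a real analytic function on $\T^d$, and let
\[A^E(x)=\begin{pmatrix}E-V(x)&-1\\1&0\end{pmatrix},\qquad E\in\R.\]
This is the transfer matrix of the operator $(H\varphi)_n=\varphi_{n+1}+\varphi_{n-1}+V(x+n\alpha)\varphi_n$. It is real, so the homotopy condition holds.

\begin{corollary}
For every minimal $\alpha$, and every energy at which $(\alpha,A^E)$ is subcritical on some strip, this cocycle is smoothly almost reducible. The conjugacies can be taken real if
\[\limsup_{|j|\to\infty}\frac{-\log\dz{j\cdot\alpha}}{|j|}<\infty.\]
For $\alpha$ in a residual set of full measure, independent of $V$ and $E$, the cocycle is almost reducible on a fixed strip by real conjugacies.
\end{corollary}

\subsection{The two topologies}
Part 2 of Theorem \ref{thm:main} has a converse.

\begin{corollary}
Let $\alpha$ be intermittently Diophantine, and let $A$ be holomorphic on $\Omega_h$ with $L(0)=0$. Then the cocycle is subcritical on $\Omega_h$ if and only if it is almost reducible on every smaller strip.
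\end{corollary}
\begin{proof}
Suppose that conjugates converge to a constant $M$ on $\Omega_{h'}$. Since $L(0)=0$, the cone argument used above shows that $M$ has spectral radius $1$. The Lyapunov exponent is invariant under conjugacy and upper semicontinuous, so $L(y)=0$ for $|y|<h'$. The other direction is Theorem \ref{thm:main}.
\end{proof}

For Liouville vectors, smooth almost reducibility is strictly weaker than almost reducibility on a strip. Section \ref{sec:liou} uses the growth bound only on the real torus. It therefore applies to $A(x)=\diag(e(x_1),e(-x_1))$, for which $L(y)=2\pi|y_1|$. The mollification and the cut-off functions in that section are not analytic. We do not know whether a null-homotopic subcritical cocycle is almost reducible on a fixed strip for every minimal $\alpha$.

\end{document}
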